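\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title{A Gauge Covariant Parametrix and the\\ Reconstruction of $L^p$ Magnetic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

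\begin{document}
\maketitle

\begin{abstract}
We show that a magnetic field of class $L^p$, for any $p>1$, can be reconstructed from boundary measurements for the magnetic Schr\"odinger operator in $\R^n$, $n\ge3$. A bounded electric potential is determined as well. The magnetic potential is real and compactly supported, and it need not be locally square integrable. We also find the threshold for the inverse problem in the Sobolev scale, which is the same in all dimensions: for potentials in $H^{s,p}$, $s\ge0$, the field is determined if $(1+s)p>2$ and is not determined if $(1+s)p<2$. The proof uses a gauge covariant parametrix, which gives a Carleman estimate on a subspace of small codimension.
\end{abstract}

\section{Introduction}

Let $n\ge3$ and let $\Omega\subseteq\R^n$ be a bounded Lipschitz domain. Write $D=-i\nabla$ and $D_W=D+W$. This paper concerns the operator
\[
H_{W,q}=D_W\cdot D_W+q,
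\]
where $q\in L^\infty(\Omega;\C)$ and the real vector field $W\in L^1(\R^n;\R^n)$ has compact support in $\Omega$.

Since $W$ may fail to be in $L^2$, the square cannot be expanded. For an open set $U$, let $H^1_W(U)$ consist of those $u\in L^2(U)$ which, for each $j$, have a representative that is locally absolutely continuous on almost every line parallel to the $x_j$ axis, with $D_ju+W_ju\in L^2(U)$. The equation $H_{W,q}u=f$ means that
\[
\int (D_Wu\cdot\ol{D_W\varphi}+qu\ol\varphi)\,dx=\int f\ol\varphi\,dx
\]
for all compactly supported $\varphi\in H^1_W(U)$. Near $\partial\Omega$ these are the usual notions. The boundary measurements are the Cauchy data
\[
C_{W,q}=\{(u|_{\partial\Omega},\partial_\nu u|_{\partial\Omega})\,;\,u\in H^1_W(\Omega),\ H_{W,q}u=0\}\subseteq H^{1/2}(\partial\Omega)\times H^{-1/2}(\partial\Omega).
\]
This set is the graph of the Dirichlet to Neumann map whenever that map exists. It does not change if one adds to $W$ the gradient of a real function compactly supported in $\Omega$. The inverse problem, a relative of Calder\'on's problem \cite{Ca}, is to find the magnetic field $\curl W$ and the potential $q$ from $C_{W,q}$.

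For $W=0$, uniqueness was proved by Sylvester and Uhlmann \cite{SU} using complex geometrical optics (CGO) solutions, and reconstruction is due to Nachman \cite{Na} and Novikov \cite{No}. Magnetic fields were treated by Sun \cite{Su} under a smallness condition and by Nakamura, Sun and Uhlmann \cite{NSU} for smooth coefficients; see also \cite{ER}. Salo \cite{Sa} reconstructed $\curl W$ for continuous $W$ with bounded divergence. Uniqueness was extended to $W\in L^\infty$ by Krupchyk and Uhlmann \cite{KU}, and to small $W\in W^{s,3}(\R^3)$, $s>0$, by Haberman \cite{Ha}. For smooth coefficients one can now also handle local data and unknown metrics \cite{OA,An,FK}. In the conductivity problem, Chen, Jiang, Liu and Tao recently proved uniqueness in $W^{1,n}$ \cite{CJLT1} and then for uniformly elliptic conductivities in $W^{1,2}$ \cite{CJLT2}.

In all the magnetic results just listed, $H_{W,q}$ is a perturbation of the Laplacian on $H^1$. Here we leave that setting. Our assumption is that for some $p>1$
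\begin{equation}\label{class}
W=W'+W'',\qquad W'\in L^{2p},\qquad W''\in L^1,\quad \curl W''\in L^p,
\end{equation}
where $W'$ and $W''$ are real and compactly supported in $\Omega$. For comparison, the scale invariant classes are $W\in L^n$ and $\curl W\in L^{n/2}$. If $p<2n/(n+2)$, then \eqref{class} allows singularities $\abs{x-x_k}^{-n/2}$ at a set of points $x_k$ which is dense in a ball. In that case no nonzero test function supported in the ball belongs to $H^1_W$. The difficulty that integrable fields need not have $L^2$ potentials is discussed in \cite{Er}.

We fix some notation. After a dilation $\ol\Omega$ lies in the open unit ball. Put $B=\{\abs x<2\}$ and $\Sigma=\{1<\abs x<2\}$, and extend $q$ by zero. The norm and inner product of $L^2$ are $\norm{\cdot}$ and $\br{\cdot,\cdot}$. We write $H_W=H_{W,0}$, and $\cD$ is the space of $v\in H^1_W(\R^n)$ with compact support in $B$ and $H_Wv\in L^2$. Given a unit vector $\eta$, let $S$ be the unit sphere of $\eta^\perp$. For $\gamma\in S$ we put $\mu=\gamma+i\eta$, so that $\mu\cdot\mu=0$.

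Our CGO solutions come from the following estimate.

\begin{thm}\label{estimate}
Let $W$ satisfy \eqref{class}, and let $q\in L^\infty(\Omega;\C)$, $\abs\eta=1$ and $\varepsilon>0$. There is a constant $C$ such that for all large $\lambda$ the inequality
\[
\lambda\norm v+\norm{D_Wv}\le C\norm{e^{\lambda\eta\cdot x}H_{W,q}e^{-\lambda\eta\cdot x}v}
\]
holds on a subspace $\cD_\lambda\subseteq\cD$ of codimension at most $\varepsilon\lambda^{n-2}$.
\end{thm}

Roughly $\lambda^{n-2}$ of the waves $e^{i\lambda\gamma\cdot x}$, $\gamma\in S$, are nearly orthogonal on $B$. The excluded directions therefore affect only a small proportion of them, and this is enough for the main result.

\begin{thm}\label{main}
Let $n\ge3$, let $W$ satisfy \eqref{class} for some $p>1$, and let $q\in L^\infty(\Omega;\C)$. Then $\curl W$ can be reconstructed from $C_{W,q}$. If $(W_1,q_1)$ and $(W_2,q_2)$ are two such pairs with the same Cauchy data, then $\curl W_1=\curl W_2$ and $q_1=q_2$.
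\end{thm}

The exponents in \eqref{class} are those of the two-dimensional Sobolev embedding. The next theorem shows that they give the true threshold in every dimension $n\ge3$. Here $H^{s,p}$ is the Bessel potential space.

\begin{thm}\label{threshold}
Let $n\ge3$, $s\ge0$ and $1<p<\infty$. Consider real potentials $W\in H^{s,p}(\R^n)$ with compact support in $\Omega$.
\begin{enumerate}
\item[(a)] If $(1+s)p>2$, the conclusions of Theorem \ref{main} hold.
\item[(b)] If $(1+s)p<2$, there are two such potentials with $C_{W_1,0}=C_{W_2,0}$ and $\curl W_1\ne\curl W_2$.
\end{enumerate}
\end{thm}

We do not treat the critical line $(1+s)p=2$, nor fields which are only integrable or measures. Unlike \cite{Sa,KU} we need $W$ to be real, and for $q$ we prove uniqueness only.

The field is found as follows.
\begin{enumerate}
\item The Cauchy data give the space $\cE$ of restrictions to $\Sigma$ of solutions in $B$. Let $\cP_{\lambda,\mu}$ be the orthogonal projection of $L^2(\Sigma)$ onto the closure of $e^{-i\lambda\mu\cdot x}\cE$.
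\item As $\lambda\to\infty$, these projections converge strongly, in the mean over $\gamma$. The limit acts separately on the planes $T$ parallel to $\gamma$ and $\eta$.
\item On almost every such plane meeting the unit ball, the limit fixes exactly one Laurent series $1+c_1z^{-1}+c_2z^{-2}+\cdots$ in $z=\mu\cdot x$. One has $\int_T\mu\cdot W=2\pi ic_1$.
\item Fourier inversion of these plane integrals gives $\curl W$.
\end{enumerate}

The idea of discarding $o(\lambda^{n-2})$ directions by means of Hilbert--Schmidt bounds is taken from \cite{CJLT1}, and averaging over complex frequencies goes back to Haberman and Tataru \cite{HT}. The amplitudes of our solutions are those of \cite{Su,ER,Sa}. What is new is the way in which $W$ is removed. We cut Faddeev's Green function into dyadic pieces. Each piece is multiplied by a magnetic phase, as in gauge invariant perturbation theory \cite{Ne}, and by a cutoff which deletes a set of small capacity where $W$ is large. Both factors depend on the scale of the piece, and the errors form a geometric series.

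Section 2 constructs the cutoffs, and Section 3 deals with the transport equation for the amplitudes. Theorem \ref{estimate} is proved in Section 4, and the CGO solutions are obtained in Section 5. Sections 6 and 7 prove Theorem \ref{main}, and Section 8 proves Theorem \ref{threshold}.

\section{Magnetic Sobolev spaces}

We first check that some familiar facts remain true for real $W\in L^1$.

\begin{prop}\label{facts}
\begin{enumerate}
\item[(a)] The form $\norm{D_Wu}^2$ on $H^1_W(\R^n)$ is closed, and $D_W$ is symmetric on this space. If $v,\sigma\in H^1_{W,\mathrm{loc}}$, then $\ol\sigma v\in W^{1,1}_{\mathrm{loc}}$ and
$D(\ol\sigma v)=\ol\sigma D_Wv-v\ol{D_W\sigma}$.
\item[(b)] If $u\in H^1_W$, then $\abs u\in H^1$ and $\abs{\nabla\abs u}\le\abs{D_Wu}$.
\item[(c)] If $\psi\in W^{1,1}$ is real, then $D_{W+\nabla\psi}=e^{-i\psi}D_We^{i\psi}$.
\item[(d)] If $H^1_W(\R^n)$ is dense in $L^2$, then $H_W$ is self-adjoint, and the kernel of $e^{-tH_W}$ is bounded in absolute value by the free heat kernel.
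\end{enumerate}
\end{prop}

\begin{proof}
Let $\Theta_j(x)=\int_{-\infty}^0W_j(x+te_j)\,dt$. Then $D_j+W_j=e^{-i\Theta_j}D_je^{i\Theta_j}$, where the last $D_j$ is a distributional derivative. This gives (a) and (b), and (c) is checked on lines. The semigroup of $(D_j+W_j)^2$ is dominated by that of $D_j^2$. Hence (d) follows from the Trotter product formula for sums of closed forms \cite{KM}, exactly as in \cite{Si}.
\end{proof}

The Leibniz rule for multiplication by smooth functions holds as usual. In particular $\cD$ is preserved by such multiplications.

We may decrease $p$ in \eqref{class}, so let $1<p<2$. We may also assume
\begin{equation}\label{sob}
W''\in W^{1,p}(\R^n).
\end{equation}
Indeed, let $\Gamma$ be the Newton kernel and $\psi=\Gamma*\operatorname{div}W''$. The components of $V=W''-\nabla\psi$ are sums of first derivatives of $\Gamma*\curl W''$. Thus $V\in W^{1,p}_{\mathrm{loc}}$ and $\psi\in W^{1,1}_{\mathrm{loc}}$, and $\psi$ is smooth off the support of $W''$. If $\theta\in C_c^\infty(\Omega)$ is real and equals $1$ near that support, then $W''-\nabla(\theta\psi)=\theta V-\psi\nabla\theta\in W^{1,p}$. This change of gauge does not affect Theorems \ref{estimate} and \ref{main}. We assume \eqref{sob} until the end of Section 7.

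From now on $r\le1$ is a power of $2$. For a dyadic cube $Q$ of side $r$, let $a_Q$ be the mean of $W''$ on $Q$, and let $a_r$ be the function equal to $a_Q$ on each such $Q$. The concentric cube of side $5r$ is denoted by $5Q$.

\begin{lemma}\label{cutoff}
There is $\kappa\in(0,1/2]$ such that for every $r$ there are functions $0\le\chi_r\le1$ and $g_r\ge0$ with
\begin{equation}\label{cut1}
\abs{\nabla\chi_r}+\chi_r\abs{W-a_Q}\le Cr^{-1/2}+g_r\quad\text{a.e.\ on }5Q
\end{equation}
for all dyadic cubes $Q$ of side $r$, and
\begin{equation}\label{cut2}
\norm{g_r}+\norm{\nabla\chi_r}+r^{-1}\norm{1-\chi_r}+r^{-1}\norm{\min(1,r\abs{a_r-a_{2r}})}\le Cr^\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Let $m=\abs{\nabla W''}$ where this exceeds $1/r$, and $m=0$ elsewhere. Then
\begin{equation}\label{msmall}
\norm m_{L^t}^t\le Cr^{p-t},\qquad 1\le t<p.
\end{equation}
Put $U=(D^2+r^{-2})^{-1}m\ge0$ and $\chi_r=1-\min(U,1)$. Test the equation for $U$ against $\min(U,1)$, first with $m$ replaced by its bounded truncations. In the limit one gets
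\[
\norm{\nabla\chi_r}^2+r^{-2}\norm{1-\chi_r}^2\le\norm m_{L^1}\le Cr^{p-1}.
\]

By \cite[Lemma 7.16]{GT}, for almost every $y\in5Q$,
\[
\abs{W''(y)-a_Q}\le C+CI(y),\qquad I(y)=\int_{\abs{x-y}\le5\sqrt n\,r}\frac{m(x)}{\abs{x-y}^{n-1}}\,dx.
\]
The kernel of $(D^2+r^{-2})^{-1}$ is at least $c\abs{x-y}^{2-n}$ on the region of integration. Splitting the integral at $\abs{x-y}=\tau$, as in \cite{He}, gives $I\le C(\tau Mm+\tau^{-1}U)$ for all $\tau>0$. Here $M$ is the Hardy--Littlewood maximal operator. Hence $I^2\le CU\,Mm$. Since $U<1$ wherever $\chi_r>0$, we have $(\chi_rI)^2\le CMm$. The function $I$ vanishes outside a fixed ball, so the maximal theorem gives $\norm{\chi_rI}^2\le C\norm m_{L^t}$ for any fixed $t\in(1,p)$.

Now \eqref{cut1} holds with
\[
g_r=\abs{\nabla\chi_r}+C\chi_rI+\abs{W'}1_{\{\abs{W'}>r^{-1/2}\}} .
\]
The last summand has squared norm at most $Cr^{p-1}$. With \eqref{msmall}, this shows that $\norm{g_r}$ is bounded by a positive power of $r$. Finally $\norm{a_r-a_{2r}}_{L^p}\le Cr$ by the Poincar\'e inequality, so
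\[
\norm{\min(1,r\abs{a_r-a_{2r}})}^2\le r^p\norm{a_r-a_{2r}}_{L^p}^p\le Cr^{2p}.\qedhere
\]
\end{proof}

By \eqref{cut1} we have $\chi_rW\in L^2$. Therefore the space
\[
\cT=\operatorname{span}\{\chi_r\varphi\,;\,\varphi\in C_c^\infty(\R^n),\ r\le1\}
\]
lies in $H^1_W(\R^n)$, and it is dense in $L^2$. It will take the place of the smooth test functions. For a dyadic cube $Q$ of side $r$ we also define
\begin{equation}\label{sigma}
\sigma_Q(y)=\chi_r(y)e^{-ia_Q\cdot y},\qquad b_Q=\ol{D_W\sigma_Q}.
\end{equation}
Then $\sigma_Q\in H^1_{W,\mathrm{loc}}$, $\abs{\sigma_Q}\le1$, and $\abs{b_Q}\le Cr^{-1/2}+g_r$ on $5Q$.

\section{The $\ol\partial$ equation on planes}

Fix $\mu=\gamma+i\eta$. We use the coordinates $z=\mu\cdot x\in\C$ and $x''\in\{\gamma,\eta\}^\perp$, and a \emph{plane} will mean a set $T=\{x''=\text{const}\}$. On each plane $\mu\cdot\nabla=2\partial_{\bar z}$.

For almost every plane, $W'\in L^{2p}(T)$ and $W''\in W^{1,p}(T)\subseteq L^{2p}(T)$. Since $2p>2$, the Cauchy transform
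\begin{equation}\label{phi}
\phi(x)=-\frac1{2\pi}\int_{\R^2}\frac{\mu\cdot W(x-y_1\gamma-y_2\eta)}{y_1+iy_2}\,dy
\end{equation}
satisfies on these planes
\[
\abs\phi\le C\norm W_{L^{2p}(T)},\qquad \phi\in W^{1,2p}_{\mathrm{loc}}(T),\qquad \mu\cdot\nabla\phi=-\mu\cdot W.
\]
Let $X_N$ be the set of $x''$ for which $\norm W_{L^{2p}(T)}\le N$. By an \emph{amplitude} we mean a function
\begin{equation}\label{amp}
w=e^{i\phi}z^jf(x''),
\end{equation}
where $j\ge0$ and $f$ is bounded, measurable, and zero outside some $X_N$.

\begin{lemma}\label{approx}
For every amplitude $w$ there are $c_k\in\cT$ with $c_k\to w$ and $\mu\cdot D_Wc_k\to0$ in $L^2(B)$.
\end{lemma}

\begin{proof}
The function $w$ is locally bounded, and $\mu\cdot Dw=-(\mu\cdot W)w\in L^2(\R^n)$. Let $w_\delta$ be its mollifications. Since $\nabla\chi_r$ and $\chi_rW$ are in $L^2$,
\[
\mu\cdot D_W(\chi_rw_\delta)=w_\delta\,\mu\cdot D\chi_r+\chi_r(\mu\cdot Dw)_\delta+\chi_r(\mu\cdot W)w_\delta\longrightarrow w\,\mu\cdot D\chi_r
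\]
in $L^2(B)$ as $\delta\to0$. Now let $r\to0$ and use \eqref{cut2}. A smooth cutoff equal to $1$ on $B$ makes the supports compact.
\end{proof}

\begin{lemma}\label{dense}
The functions $\ol\mu\cdot D_Wc$, $c\in\cT$, are dense in $L^2(B)$.
\end{lemma}

\begin{proof}
Let $u\in L^2(B)$, extended by zero, be orthogonal to these functions. Take $c=\chi_r\varphi(z)f(x'')$ with $\varphi,f\in C_c^\infty$. By Fubini's theorem and separability, on almost every plane
\[
\int_Tu\,\ol{\big(\chi_r\,\ol\mu\cdot(D+W)\varphi+\varphi\,\ol\mu\cdot D\chi_r\big)}=0\qquad\text{for all $r$ and $\varphi$}.
\]
By \eqref{cut2}, $\sum_r\norm{1-\chi_r}_{H^1}^2<\infty$. Hence $1-\chi_r\to0$ in $H^1(T)$ for almost every $T$, and on such a plane $\mu\cdot(D+W)u=0$ in the sense of distributions. Since $u\in L^2(T)$ and $Wu\in L^1(T)$, the equation may be tested against bounded, compactly supported $H^1$ functions such as $e^{-i\phi}\varphi$. It follows that $e^{-i\phi}u$ is an entire function of $z$. It has compact support, so $u=0$.
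\end{proof}

\section{Proof of Theorem \ref{estimate}}

Let $\lambda\ge1$. For $v\in\cD$ we write
\[
Pv=e^{\lambda\eta\cdot x}H_{W,q}e^{-\lambda\eta\cdot x}v=(H_{W,q}+2i\lambda\eta\cdot D_W-\lambda^2)v,\qquad Jv=(v,\lambda^{-1}D_Wv).
\]
The aim is to prove $\norm{Jv}\le C\lambda^{-1}\norm{Pv}$ on a large subspace. Taking the real part of $\br{Pv,v}$ gives
\begin{equation}\label{energy}
\norm{Jv}\le C\norm v+C\lambda^{-2}\norm{Pv}.
\end{equation}

We need two lemmas. The first connects $P$ with the transport equation.

\begin{lemma}\label{transport}
For each $c\in\cT$ there are $e_{\lambda,\gamma}\in L^2(\R^n;\C^{n+1})$, continuous in $\gamma\in S$, such that $\sup_\gamma\norm{e_{\lambda,\gamma}}\to0$ as $\lambda\to\infty$ and
\[
\lambda^{-1}\br{Pv,e^{i\lambda\gamma\cdot x}c}=2\br{v,e^{i\lambda\gamma\cdot x}\,\ol\mu\cdot D_Wc}+\br{Jv,e^{i\lambda\gamma\cdot x}e_{\lambda,\gamma}},\qquad v\in\cD.
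\]
\end{lemma}

\begin{proof}
Put $\tilde v=e^{-i\lambda\gamma\cdot x}v$. Since $\mu\cdot\mu=0$ and $D_W$ is symmetric,
\[
\br{Pv,e^{i\lambda\gamma\cdot x}c}=2\lambda\br{\tilde v,\ol\mu\cdot D_Wc}+\br{D_W\tilde v,D_Wc}+\br{q\tilde v,c}.
\]
For any $F\in\cT^n$ the middle term equals $\br{D_W\tilde v,D_Wc-F}+\br{\tilde v,D_W\cdot F}$. So the identity holds with
\[
e_{\lambda,\gamma}=\big(-\gamma\cdot(D_Wc-F)+\lambda^{-1}(D_W\cdot F+\ol qc),\ D_Wc-F\big).
\]
Let $F=F_\lambda$ tend to $D_Wc$ in $L^2$ so slowly that $\norm{D_W\cdot F_\lambda}=o(\lambda)$.
\end{proof}

The second lemma concerns the free operator $P_0=\ell(D)$, where $\ell(\xi)=(\xi+i\lambda\eta)^2$. Its symbol vanishes on $\lambda S$. Let $d(\xi)=\dist(\xi,\lambda S)$, and let $G$ be Faddeev's fundamental solution, $\hat G=1/\ell$. Fix $\beta\in C_c^\infty(\{\abs x<1\})$ with $\beta=1$ near $0$, put $\beta_r(x)=\beta(x/r)$, and define
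\[
K_r=\delta_0-P_0(\beta_rG),\qquad G_r=(\beta_{2r}-\beta_r)G.
\]
These are smooth functions supported in $\abs x\le r$ and $\abs x\le2r$ respectively, and
\begin{equation}\label{tele}
P_0G_r=K_r-K_{2r}.
\end{equation}

\begin{lemma}\label{kernels}
Let $r\ge1/\lambda$, and let $k$ be one of $K_r$, $r^{-1}\lambda G_r$ and $r^{-1}DG_r$. Then for every $N$
\[
\abs{\hat k(\xi)}\le C_N(1+rd(\xi))^{-N},\qquad \norm k\le Cr^{-1}\lambda^{(n-2)/2}.
\]
\end{lemma}

\begin{proof}
We claim that if $\alpha\in C_c^\infty(\R^n\setminus0)$ and $\alpha_r(x)=\alpha(x/r)$, then
\begin{equation}\label{annular}
\abs{\widehat{\alpha_rG}}\le C_N\frac r\lambda(1+rd)^{-N}.
\end{equation}
By scaling to $\lambda=1$, one sees that $\abs\ell$ is comparable to $d(\lambda+d)$. Hence $\abs{\nabla^j(1/\ell)}\le C_j\lambda^{-1}d^{-1-j}$. Using a cutoff which is smooth at scale $1/r$, write $1/\ell=m_1+m_2$ with $m_1$ supported in $\{d\le3/r\}$ and $m_2$ in $\{d\ge1/r\}$.

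The sphere $\lambda S$ has codimension two and radius at least $1/r$. So the integral of $\abs{m_1}$ over any ball of radius $1/r$ is at most $C\lambda^{-1}r^{1-n}$, and $\hat\alpha_r*m_1$ obeys the bound in \eqref{annular}. For $m_2$, write $\alpha=\abs x^{2N}\tilde\alpha$. Then $\hat\alpha_r*m_2=\hat{\tilde\alpha}_r*(r^{-2N}(D_\xi^2)^Nm_2)$, and the last factor is bounded by $C(r/\lambda)(1+rd)^{-2N}$. Convolution with $\hat{\tilde\alpha}_r$ preserves this bound because $d$ is $1$-Lipschitz. This proves \eqref{annular}.

The first estimate of the lemma follows, since $\lambda+\abs\xi\le2\lambda(1+rd)$ and
\[
K_r=(D^2\beta_r)G-2(D+i\lambda\eta)\cdot((D\beta_r)G).
\]
The second follows from the first by Plancherel's theorem, since $\{d\le t\}$ has volume at most $Ct^2(\lambda+t)^{n-2}$.
\end{proof}

Errors will be measured in the norm
\[
[E]=\inf\{\norm{E'}+\lambda^{-(n-2)/2}\norm{E''}_{\HS}\,;\,E=E'+E''\},
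\]
where $E$ maps $L^2(\R^n;\C^{n+1})$ into a Hilbert space, $\norm{E'}$ is the operator norm and $\HS$ denotes the Hilbert--Schmidt norm. An operator acting on $v$ is regarded as acting on the first component of $Jv$. Finitely many terms $\norm{E_iJv}$ can be combined into one by taking the direct sum of the target spaces.

\begin{proof}[Proof of Theorem \ref{estimate}]
A bounded $q$ is absorbed by the left hand side for large $\lambda$, so we take $q=0$. Let $\sigma=\sigma_Q$ and $b=b_Q$ be as in \eqref{sigma}. Proposition \ref{facts}(a) gives $D(\ol\sigma v)=\ol\sigma D_Wv-bv$. Testing $H_Wv$ against $\sigma\varphi$ with $\varphi\in C_c^\infty$ gives $D\cdot(\ol\sigma D_Wv)=\ol\sigma H_Wv-b\cdot D_Wv$. Therefore
\begin{equation}\label{basic}
P_0(\ol\sigma v)=\ol\sigma Pv-b\cdot D_Wv-(D+2i\lambda\eta)\cdot(bv)
\end{equation}
in the sense of distributions. Define averaging operators $A_r$ by
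\[
A_rv(x)=\int K_r(x-y)e^{ia_r(x)\cdot(y-x)}\chi_r(y)v(y)\,dy .
\]
On a dyadic cube $Q$ of side $r$ we have $A_rv=e^{-ia_Q\cdot x}K_r*(\ol\sigma_Qv)$. We shall bound $v$ by $A_rv$ for $r$ near $1/\lambda$, and then increase $r$.

\medskip\noindent\emph{Step 1}: The scale of the wavelength

\medskip
Let $r=r_0$ be the power of $2$ in $[1/\lambda,2/\lambda)$. Call a dyadic cube $Q$ of side $r$ good if
\[
\int_{5Q}\big(r^2g_r^2+(1-\chi_r)^2\big)\,dx\le r^{n+\kappa}.
\]
By \eqref{cut2}, the union $Z$ of the other cubes has measure at most $Cr^{2+\kappa}$.

When $\lambda=1$, the function $e^{-\eta\cdot x}G$ is a fundamental solution of $D^2$, so $G\in W^{1,1}_{\mathrm{loc}}$. Scaling then gives $\lambda\norm{\beta_rG}_{L^1}+\norm{D(\beta_rG)}_{L^1}\le C/\lambda$. Convolving \eqref{basic} with $\beta_rG$, we obtain
\[
\norm{\ol\sigma_Qv-K_r*(\ol\sigma_Qv)}_{L^1(Q)}\le C\lambda^{-2}\norm{Pv}_{L^1(5Q)}+C\lambda^{-1}\norm{b_Q}_{L^2(5Q)}\norm{Jv}_{L^2(5Q)}.
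\]
Also $\abs v=\abs{\ol\sigma_Qv}+(1-\chi_r)\abs v$. On a good cube it follows that
\[
r^{-n/2}\norm v_{L^1(Q)}\le\norm{A_rv}_{L^2(Q)}+C\lambda^{-2}\norm{Pv}_{L^2(5Q)}+Cr^{\kappa/2}\norm{Jv}_{L^2(5Q)}.
\]
For every $\delta>0$ one has $\norm f_{L^2(Q)}\le\delta r\norm{\nabla f}_{L^2(Q)}+C_\delta r^{-n/2}\norm f_{L^1(Q)}$. We apply this to $f=\abs v$, using Proposition \ref{facts}(b), and sum the squares over the good cubes:
\[
\norm v_{L^2(\R^n\setminus Z)}\le(C\delta+C_\delta r^{\kappa/2})\norm{Jv}+C_\delta\big(\norm{A_rv}+\lambda^{-2}\norm{Pv}\big).
\]

On $Z$ we use the heat semigroup at time $t=\delta^2\lambda^{-2}$. The spectral theorem gives $\norm{v-e^{-tH_W}v}\le\delta\norm{Jv}$, and Proposition \ref{facts}(d) gives
\[
\norm{1_Ze^{-tH_W}}_{\HS}^2\le C\abs Zt^{-n/2}\le C_\delta\lambda^{n-2-\kappa}.
\]
Fix $\delta$ small and use \eqref{energy}. For large $\lambda$ the terms with $\norm{Jv}$ are absorbed, leaving
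\begin{equation}\label{step1}
\norm{Jv}\le C\norm{A_{r_0}v}+C\lambda^{-2}\norm{Pv}+\norm{EJv},\qquad[E]\le C\lambda^{-\kappa/2}.
\end{equation}

\medskip\noindent\emph{Step 2}: Doubling the scale

\medskip
We show that for $r_0\le r\le1/2$
\begin{equation}\label{step2}
A_rv=A_{2r}v+R_rPv+E_rJv,\qquad\norm{R_r}\le Cr/\lambda,\quad[E_r]\le Cr^\kappa.
\end{equation}
Suppose that $k$ is supported in $\abs x\le2r$, and consider the operator $f\mapsto\sum_Q1_Q\,k*(m_Qf)$, where $Q$ runs over the dyadic cubes of side $r$. The cubes $5Q$ have bounded overlap, so its operator norm and Hilbert--Schmidt norm are at most
\begin{equation}\label{patch}
C\norm{\hat k}_{L^\infty}\sup_Q\norm{m_Q}_{L^\infty(5Q)}\qquad\text{and}\qquad\norm k\Big(\sum_Q\norm{m_Q}_{L^2(5Q)}^2\Big)^{1/2},
\end{equation}
respectively.

Let $A_r'$ be defined like $A_r$, but with $K_{2r}$ in place of $K_r$. By \eqref{tele} and \eqref{basic}, on $Q$ we have
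\[
e^{ia_Q\cdot x}(A_r-A_r')v=G_r*(\ol\sigma_QPv)-(\lambda G_r)*(b_Q\cdot\lambda^{-1}D_Wv)-((D+2i\lambda\eta)G_r)*(b_Qv).
\]
The first term gives $R_r$, which is bounded as claimed by Lemma \ref{kernels} and \eqref{patch}. In the other two terms, split $b_Q$ on $5Q$ into a part bounded by $Cr^{-1/2}$ and a part bounded by $g_r$. The first part gives an operator of norm at most $Cr^{1/2}$. The second gives one of Hilbert--Schmidt norm at most $C\lambda^{(n-2)/2}\norm{g_r}\le C\lambda^{(n-2)/2}r^\kappa$.

The kernel of $A_r'-A_{2r}$ is bounded by
\[
C\abs{K_{2r}(x-y)}\big(\min(1,r\abs{a_r(x)-a_{2r}(x)})+\abs{\chi_r(y)-\chi_{2r}(y)}\big).
\]
By \eqref{cut2} and Lemma \ref{kernels}, its $L^2$ norm is also at most $C\lambda^{(n-2)/2}r^\kappa$. This proves \eqref{step2}.

Fix a power of two $\rho\le1$. Summing \eqref{step2} over $r_0\le r<\rho$ and using \eqref{step1}, we get for large $\lambda$
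\begin{equation}\label{summed}
\norm{Jv}\le C\norm{A_\rho v}+C\lambda^{-1}\norm{Pv}+\norm{EJv},\qquad\limsup_{\lambda\to\infty}\,[E]\le C\rho^\kappa,
\end{equation}
with $C$ independent of $\rho$.

\medskip\noindent\emph{Step 3}: A fixed scale

\medskip
Call a $\lambda$-dependent operator $L$ on $L^2(B)$ \emph{controlled} if for every $\delta>0$ there are a constant $C$ and operators $E$ such that, for large $\lambda$,
\[
\norm{Lv}\le C\lambda^{-1}\norm{Pv}+\norm{EJv}\quad(v\in\cD),\qquad[E]\le\delta.
\]
Finite sums and finite direct sums of controlled operators are controlled. So is any $L$ for which $\limsup\,[L-L']$ can be made arbitrarily small with $L'$ controlled. We shall prove that $A_\rho$ is controlled.

For $h\in L^2(B\times S)$ define $\cF_h:L^2(B)\to L^2(S)$ by
\[
\cF_hv(\gamma)=\lambda^{(n-2)/2}\br{v,e^{i\lambda\gamma\cdot x}h(\cdot,\gamma)}.
\]
The Hilbert--Schmidt norm of this operator is $\lambda^{(n-2)/2}\norm h$, so $[\cF_h]\le\norm h$. We also have the trace inequality
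\begin{equation}\label{trace}
\lambda^{n-2}\int_S\abs{\hat f(\lambda\gamma)}^2\,d\gamma\le C\norm f^2,\qquad f\in L^2(B).
\end{equation}
To see this, note that $\hat f=\hat f*\omega$ for a fixed Schwartz function $\omega$. Then $\abs{\hat f}^2\le C\abs{\hat f}^2*\abs\omega$, and the part of $\lambda S$ in any unit ball has bounded area.

Suppose first that $h=f(\gamma)\,\ol\mu\cdot D_Wc$ with $f\in L^\infty(S)$ and $c\in\cT$. By Lemma \ref{transport},
\[
2\cF_hv=\lambda^{-1}\cF_{fc}Pv+EJv,\qquad[E]\to0.
\]
The operators $\cF_{fc}$ are uniformly bounded by \eqref{trace}, since $f$ and $c$ are bounded. So $\cF_h$ is controlled. Such functions $h$ span a dense subspace of $L^2(B\times S)$. Indeed, a function orthogonal to all of them is, for almost every $\gamma$, orthogonal to $\ol\mu\cdot D_Wc$ for all $c\in\cT$ (countably many $c$ suffice), and it vanishes by Lemma \ref{dense}. Hence $\cF_h$ is controlled for every $h\in L^2(B\times S)$.

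Only finitely many cubes $Q$ of side $\rho$ contribute to $A_\rho v$. It is therefore enough to consider the operator $v\mapsto\hat K_\rho\,\widehat{\ol\sigma_Qv}$ for one of them. By Lemma \ref{kernels}, its part in $\{d>N\}$ has norm at most $C/(\rho N)$. In $\{d\le N\}$ we use the coordinates $\xi=(\lambda+t_1)\gamma+t_2\eta$, $\abs t\le N$. For $\lambda>2N$,
\[
\int_{d\le N}\abs{\hat K_\rho\,\widehat{\ol\sigma_Qv}}^2\,d\xi\le C\int_{\abs t\le N}\norm{\cF_{h_t}v}^2\,dt,\qquad h_t=\sigma_Qe^{i(t_1\gamma+t_2\eta)\cdot x}.
\]
The map $t\mapsto h_t\in L^2(B\times S)$ is continuous and independent of $\lambda$. Replacing it by a step function changes the operator $v\mapsto(\cF_{h_t}v)_{\abs t\le N}$ arbitrarily little in the norm $[\,\cdot\,]$, and the resulting operator is controlled. Since $N$ is arbitrary, $A_\rho$ is controlled.

\medskip\noindent\emph{Step 4}: The subspace

\medskip
Choose $\rho$ small in \eqref{summed}, and then apply Step 3. For large $\lambda$ this gives
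\[
\norm{Jv}\le C\lambda^{-1}\norm{Pv}+\norm{(E'+E'')Jv},\qquad\norm{E'}\le\tfrac14,\quad\norm{E''}_{\HS}^2\le\tfrac{\varepsilon}{16}\lambda^{n-2}.
\]
At most $\varepsilon\lambda^{n-2}$ singular values of $E''$ exceed $1/4$. Let $\cD_\lambda$ consist of those $v\in\cD$ for which $Jv$ is orthogonal to the corresponding singular vectors. On $\cD_\lambda$ the last term is at most $\frac12\norm{Jv}$, and the theorem follows.
\end{proof}

\section{Complex geometrical optics solutions}

Let $\Sol(W,q)$ be the space of solutions of $H_{W,q}u=0$ in $L^2(B)\cap H^1_{W,\mathrm{loc}}(B)$. Fix a radial function $\theta\in C_c^\infty(B)$ which equals $1$ near $\{\abs x\le1\}$. We first observe that
\begin{equation}\label{perp}
\Sol(W,q)=(H_{W,\ol q}\cD)^\perp\quad\text{in }L^2(B).
\end{equation}
Solutions clearly belong to the right hand side. Conversely, a function $u$ in the right hand side is harmonic in $\Sigma$. For $v$ in the domain of the self-adjoint operator $H_W$ we have $\theta v\in\cD$. It follows that $\br{\theta u,H_Wv}=\br{f,v}$, where $f=2D\theta\cdot Du+uD^2\theta-qu\in L^2$. Hence $\theta u$ is in the domain of $H_W$ and $H_W(\theta u)=f$, which proves \eqref{perp}.

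\begin{prop}\label{cgo}
Fix $\eta$. Every sequence $\lambda\to\infty$ has a subsequence along which the following holds for almost every $\gamma\in S$. For each amplitude $w$ there are $u_\lambda\in\Sol(W,q)$ with
\[
e^{-i\lambda\mu\cdot x}u_\lambda\to w\quad\text{in }L^2(B).
\]
\end{prop}

\begin{proof}
Consider the countably many families $w_\gamma=e^{i\phi}z^j(x'')^\alpha1_{X_N}(x'')$, with $j$ and $N$ nonnegative integers and $\alpha$ a multi-index. Here $x''$ is regarded as a vector in $\R^n$. Each family is a bounded measurable function on $B\times S$. For fixed $\gamma$, the closed span of these functions in $L^2(B)$ contains all amplitudes. By a diagonal argument it suffices to prove, for each family, that
\begin{equation}\label{mean}
\int_S\dist\big(e^{i\lambda\gamma\cdot x}w_\gamma,\ e^{\lambda\eta\cdot x}\Sol(W,q)\big)^2\,d\gamma\to0.
\end{equation}

Let $P^*$ be the operator $P$ with $(q,\eta)$ replaced by $(\ol q,-\eta)$. By \eqref{perp}, the distance in \eqref{mean} is the norm of the projection of $e^{i\lambda\gamma\cdot x}w_\gamma$ onto the closure of $P^*\cD$. Apply Theorem \ref{estimate} to $P^*$ with some $\varepsilon>0$. The closure of $P^*\cD$ is an orthogonal sum $Y_0\oplus Y_1$, where $Y_0$ is the closure of $P^*\cD_\lambda$ and $\dim Y_1\le\varepsilon\lambda^{n-2}$.

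For $v\in\cD_\lambda$ and $c\in\cT$, Lemma \ref{transport} applied to $P^*$ gives
\[
\abs{\br{P^*v,e^{i\lambda\gamma\cdot x}w_\gamma}}\le\big(\norm{w_\gamma-c}_{L^2(B)}+C_\varepsilon\norm{\mu\cdot D_Wc}_{L^2(B)}+o(1)\big)\norm{P^*v}.
\]
By Lemma \ref{approx}, the projection onto $Y_0$ tends to zero for each $\gamma$. By dominated convergence it tends to zero in $L^2(B\times S)$.

To treat $Y_1$, approximate $w$ in $L^2(B\times S)$ by a finite sum $w'=\sum f_i(\gamma)h_i(x)$ with bounded factors. If $(y_l)$ is an orthonormal basis of $Y_1$, then \eqref{trace} gives
\[
\sum_l\int_S\abs{\br{y_l,e^{i\lambda\gamma\cdot x}w'_\gamma}}^2\,d\gamma\le C_{w'}\lambda^{2-n}\dim Y_1\le C_{w'}\varepsilon.
\]
So the upper limit of the integral in \eqref{mean} is at most $2\norm{w-w'}^2+2C_{w'}\varepsilon$. Let $\varepsilon\to0$, and then let $w'\to w$.
\end{proof}

Since $W$ is real, replacing $\eta$ by $-\eta$ conjugates $\mu$, $z$ and $\phi$. We apply the proposition also to $(\ol q,-\eta)$ and pass to a further subsequence. For almost every $\gamma$, and all $j$ and $f$ as in \eqref{amp}, this gives
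\begin{equation}\label{adjoint}
u_\lambda^*\in\Sol(W,\ol q),\qquad e^{i\lambda\mu\cdot x}\ol{u_\lambda^*}\to e^{-i\phi}z^jf(x'')\quad\text{in }L^2(B).
\end{equation}

\section{Reconstruction of the magnetic field}

Let $\cE=\Sol(W,q)|_\Sigma$. A harmonic function in $L^2(B\setminus\ol\Omega)$ extends to an element of $\Sol(W,q)$ exactly when it is $H^1$ near $\partial\Omega$ and its Cauchy data belong to $C_{W,q}$. So $\cE$ is known from the measurements, and so is the orthogonal projection $\cP_{\lambda,\mu}$ onto the closure of $e^{-i\lambda\mu\cdot x}\cE$.

For a plane $T$ with $W\in L^{2p}(T)$, let $M_T$ consist of those $F\in L^2(\Sigma\cap T)$ for which $e^{-i\phi}F$ extends holomorphically to the disc $B\cap T$. This is the closed span of the functions $e^{i\phi}z^j$, $j\ge0$. Let $\cP_T$ be the orthogonal projection onto $M_T$, and put
\[
M_\mu=\{F\in L^2(\Sigma)\,;\,F|_T\in M_T\text{ for almost every }T\}.
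\]
The orthogonal projection $\cP_\mu$ onto $M_\mu$ acts as $\cP_T$ on almost every plane. The restrictions of the amplitudes span a dense subspace of $M_\mu$, because a function orthogonal to all of them is orthogonal to $M_T$ on almost every plane.

\begin{prop}\label{limit}
For every $\eta$ and every $F\in L^2(\Sigma)$,
\[
\lim_{\lambda\to\infty}\int_S\norm{\cP_{\lambda,\mu}F-\cP_\mu F}^2\,d\gamma=0.
\]
\end{prop}

\begin{proof}
Every sequence has a subsequence along which Proposition \ref{cgo} and \eqref{adjoint} hold for almost every $\gamma$. By dominated convergence it is enough to prove $\cP_{\lambda,\mu}F\to\cP_\mu F$ along such a subsequence and for such $\gamma$. If $F\in M_\mu$, this follows from Proposition \ref{cgo}. If $F\perp M_\mu$, we use $\norm{\cP_{\lambda,\mu}F}^2=\br{\cP_{\lambda,\mu}F,F}$. It then remains to show that any weak limit $F_\infty$ of a bounded sequence $F_\lambda=e^{-i\lambda\mu\cdot x}u_\lambda|_\Sigma$, with $u_\lambda\in\Sol(W,q)$, belongs to $M_\mu$.

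In $\Sigma$ we have $(D^2+2\lambda\mu\cdot D)F_\lambda=0$. Hence $\mu\cdot DF_\infty=0$, and $F_\infty$ is holomorphic on $\Sigma\cap T$ for almost every $T$. By the Caccioppoli inequality $\lambda^{-1}DF_\lambda$ is bounded in $L^2_{\mathrm{loc}}(\Sigma)$, so it tends weakly to zero there. Since $\theta u_\lambda\in\cD$, \eqref{perp} gives
\[
0=\br{H_{W,q}(\theta u_\lambda),u_\lambda^*}=\int_\Sigma\big(2D\theta\cdot(D+\lambda\mu)F_\lambda+F_\lambda D^2\theta\big)\,e^{i\lambda\mu\cdot x}\ol{u_\lambda^*}\,dx.
\]
Divide by $\lambda$ and use the strong convergence in \eqref{adjoint}. Since $f$ is arbitrary, we obtain on almost every plane
\[
\int_Te^{-i\phi}F_\infty\,z^j\,\partial_{\bar z}\theta=0,\qquad j\ge0.
\]
If $\abs{x''}<1$, then $e^{-i\phi}F_\infty$ is holomorphic on the annulus $\Sigma\cap T$, and these integrals are nonzero multiples of its Laurent coefficients of negative index. Thus $F_\infty|_T\in M_T$. If $\abs{x''}>1$, then $\phi=0$ and $\Sigma\cap T=B\cap T$, so the same conclusion holds.
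\end{proof}

Applying Proposition \ref{limit} to the monomials in $x$, we find $\cP_T$ for almost every $\gamma$ and almost every plane $T$. The next lemma extracts a linear functional of $W$ from $\cP_T$.

\begin{lemma}
Let $\abs{x''}<1$ and $W\in L^{2p}(T)$. The equation $\cP_TF=F$ has exactly one solution $F\in L^2(\Sigma\cap T)$ of the form $F=1+\sum_{j\ge1}c_jz^{-j}$, and
\[
\int_T\mu\cdot W=2\pi ic_1.
\]
\end{lemma}

\begin{proof}
By \eqref{phi}, $\phi$ is holomorphic on $T$ outside the unit ball, and $\phi=-(2\pi z)^{-1}\int_T\mu\cdot W+O(z^{-2})$ at infinity. So $F=e^{i\phi}$ is a solution with the stated $c_1$. If $F$ is any solution, then $e^{-i\phi}F$ extends to an entire function which tends to $1$ at infinity. Hence $F=e^{i\phi}$.
\end{proof}

Since $W$ is real, $\int_T\gamma\cdot W=-2\pi\operatorname{Im}c_1$. Therefore
\[
\gamma\cdot\hat W(\xi)=-2\pi\int_{\abs{x''}<1}e^{-ix''\cdot\xi}\operatorname{Im}c_1(x'')\,dx'',\qquad\xi\perp\gamma,\eta .
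\]
This gives the left hand side for every $\eta$ and almost every $\gamma$, and then for every $\gamma$ because $\hat W$ is continuous. Given $\xi$ and a unit vector $\gamma\perp\xi$, a suitable $\eta$ exists since $n\ge3$. Taking $\gamma$ parallel to $\xi_je_k-\xi_ke_j$, we obtain $\xi_j\hat W_k-\xi_k\hat W_j$. This is the Fourier transform of $D_jW_k-D_kW_j$, so $\curl W$ has been reconstructed.

\section{Determination of the electric potential}

Suppose that $C_{W_1,q_1}=C_{W_2,q_2}$. The two pairs have the same space $\cE$, and by Section 6 they have the same field. Hence $W_1-W_2=\nabla\psi$ for a real $\psi\in W^{1,1}$ which vanishes outside the unit ball. Multiplication by $e^{i\psi}$ does not change $\cE$, so we may assume $W_1=W_2=W$.

Given $u_1\in\Sol(W,q_1)$, choose $u_2\in\Sol(W,q_2)$ which agrees with $u_1$ on $\Sigma$. Then $u_1-u_2\in\cD$ and $H_{W,q_2}(u_1-u_2)=(q_2-q_1)u_1$. By \eqref{perp},
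\[
\int(q_1-q_2)u_1\ol{u^*}\,dx=0,\qquad u^*\in\Sol(W,\ol{q_2}).
\]
Insert the solutions of Proposition \ref{cgo} and \eqref{adjoint}, with $j=0$ and along a common subsequence. The exponentials cancel, and so do the factors $e^{\pm i\phi}$. For every $\eta$ and almost every $\gamma$ we obtain
\[
\int(q_1-q_2)e^{-ix''\cdot\xi}1_{X_N}(x'')\,dx=0,\qquad\xi\perp\gamma,\eta .
\]
Let $N\to\infty$. By continuity the Fourier transform of $q_1-q_2$ vanishes everywhere. This completes the proof of Theorem \ref{main}.

\section{The threshold in Sobolev spaces}

\begin{proof}[Proof of Theorem \ref{threshold}(a)]
If $s=0$ or $s\ge1$, it is clear that $W$ belongs to the class \eqref{class}. If $0<s<1$, put $t=(1+s)p/2>1$. By complex interpolation \cite[Theorem 6.4.5]{BL},
\[
H^{s,p}=[L^{2t},W^{1,t}]_s\subseteq L^{2t}+W^{1,t}.
\]
Taking real parts and multiplying by a cutoff gives \eqref{class} with $t$ in place of $p$.
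\end{proof}

For part (b) we build a screen out of small magnets. Each magnet acts like a Dirichlet obstacle of its own size, and many small obstacles can have a large combined effect, as in \cite{CM}.

\begin{proof}[Proof of Theorem \ref{threshold}(b)]
We now choose the scale so that $\Omega$ contains $K=[0,1]^n$. For $k\ge3$ let
\[
h=2^{-k},\qquad\rho=h^{(n-1)/(n-2)},\qquad L_k=\{x\in K\,;\,h\le\dist(x,\partial K)\le2h\}.
\]
The layer $L_k$ consists of $O(h^{1-n})=O(\rho^{2-n})$ dyadic cubes $Q$ of side $h$. Let $x_Q$ be the center of $Q$, and let $Q'$ be the concentric cube of side $\rho$. Fix a real vector field $V\in C_c^\infty((-\frac12,\frac12)^n)$ with $\curl V\ne0$, and put
\[
W_1=\sum_{k\ge3}V_k,\qquad V_k(x)=\sum_{Q\subseteq L_k}\rho^{-1}V((x-x_Q)/\rho).
\]
Then $\norm{V_k}_{L^p}\le C\rho^{2/p-1}$ and $\norm{V_k}_{W^{1,p}}\le C\rho^{2/p-2}$. If $(1+s)p<2$, then $s<1$, and interpolation gives the summable bound $\norm{V_k}_{H^{s,p}}\le C\rho^{2/p-1-s}$. So $W_1\in H^{s,p}$. Let $W_2=W_1+V_0$, where $V_0$ is any real smooth vector field supported in $(\frac14,\frac34)^n$ with $\curl V_0\ne0$.

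Let $W$ be either potential, let $u\in H^1_W(\Omega)$, and put $f=\abs u$. We claim that $f$ has zero trace on $\partial K$. On the unit cube, $D_Vv=0$ implies that $\abs v$ is constant and $v\curl V=0$, so $v=0$. By compactness and scaling,
\[
\rho^{-2}\int_{Q'}f^2\,dx\le C\int_{Q'}\abs{D_Wu}^2\,dx.
\]
If $f_Q$ is the mean of $f$ on $Q$, the H\"older and Sobolev--Poincar\'e inequalities give
\[
\rho^{-2}\int_{Q'}\abs{f-f_Q}^2\,dx\le\norm{f-f_Q}_{L^{2n/(n-2)}(Q)}^2\le C\int_Q\abs{D_Wu}^2\,dx.
\]
Hence $h^{n-1}f_Q^2=\rho^{n-2}f_Q^2\le C\int_Q\abs{D_Wu}^2$. Using the Poincar\'e inequality and summing over $Q$, we find
\[
h^{-1}\int_{L_k}f^2\,dx\le C\int_{L_k}\abs{D_Wu}^2\,dx\to0\qquad\text{as }k\to\infty.
\]
Since $f\in H^1$, the left hand side tends to $\int_{\partial K}f^2\,dS$. This proves the claim.

Thus on almost every coordinate line $u$ vanishes where the line crosses $\partial K$. It follows that $1_{\Omega\setminus K}u$ belongs to both $H^1_{W_1}$ and $H^1_{W_2}$, with covariant gradient $1_{\Omega\setminus K}D_Wu$. The same applies to the test functions in the weak formulation. So if $u$ solves one of the equations $H_{W_j,0}u=0$, then $1_{\Omega\setminus K}u$ solves both, and it has the same Cauchy data as $u$. Therefore $C_{W_1,0}=C_{W_2,0}$, although $\curl W_1\ne\curl W_2$.
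\end{proof}

\begin{thebibliography}{99}\small

\bibitem{An} \emph{The anisotropic Calder\'on problem and its linearizations from local boundary measurements}, preprint, arXiv:2612.32591.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation spaces}, Springer, 1976.

\bibitem{Ca} A. P. Calder\'on, \emph{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., 1980, 65--73.

\bibitem{CJLT1} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Determining $W^{1,n}$ conductivities for Calder\'on's problem in $\R^n$}, arXiv:2610.01529.

\bibitem{CJLT2} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Revisiting the borderline between visibility and invisibility in the Calder\'on problem}, arXiv:2612.17170.

\bibitem{CM} D. Cioranescu and F. Murat, \emph{A strange term coming from nowhere}, Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997, 45--93.

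\bibitem{Er} L. Erd\H{o}s, \emph{Recent developments in quantum mechanics with magnetic fields}, arXiv:math-ph/0510055.

\bibitem{ER} G. Eskin and J. Ralston, \emph{Inverse scattering problem for the Schr\"odinger equation with magnetic potential at a fixed energy}, Comm. Math. Phys. 173 (1995), 199--224.

\bibitem{FK} A. Feizmohammadi and K. Krupchyk, \emph{Complex geometric optics and the local Calder\'on problem}, arXiv:2612.48908.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{Ha} B. Haberman, \emph{Unique determination of a magnetic Schr\"odinger operator with unbounded magnetic potential from boundary data}, arXiv:1512.01580.

\bibitem{HT} B. Haberman and D. Tataru, \emph{Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J. 162 (2013), 497--516.

\bibitem{He} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972), 505--510.

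\bibitem{KM} T. Kato and K. Masuda, \emph{Trotter's product formula for nonlinear semigroups generated by the subdifferentials of convex functionals}, J. Math. Soc. Japan 30 (1978), 169--178.

\bibitem{KU} K. Krupchyk and G. Uhlmann, \emph{Uniqueness in an inverse boundary problem for a magnetic Schr\"odinger operator with a bounded magnetic potential}, Comm. Math. Phys. 327 (2014), 993--1009.

\bibitem{Na} A. Nachman, \emph{Reconstructions from boundary measurements}, Ann. of Math. 128 (1988), 531--576.

\bibitem{NSU} G. Nakamura, Z. Sun and G. Uhlmann, \emph{Global identifiability for an inverse problem for the Schr\"odinger equation in a magnetic field}, Math. Ann. 303 (1995), 377--388.

\bibitem{Ne} G. Nenciu, \emph{On asymptotic perturbation theory for quantum mechanics: almost invariant subspaces and gauge invariant magnetic perturbation theory}, J. Math. Phys. 43 (2002), 1273--1298.

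\bibitem{No} R. G. Novikov, \emph{Multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$}, Funct. Anal. Appl. 22 (1988), 263--272.

\bibitem{OA} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 2026, github.com/openai/math.

\bibitem{Sa} M. Salo, \emph{Semiclassical pseudodifferential calculus and the reconstruction of a magnetic field}, Comm. Partial Differential Equations 31 (2006), 1639--1666; arXiv:math/0602290.

\bibitem{Si} B. Simon, \emph{Maximal and minimal Schr\"odinger forms}, J. Operator Theory 1 (1979), 37--47.

\bibitem{Su} Z. Sun, \emph{An inverse boundary value problem for Schr\"odinger operators with vector potentials}, Trans. Amer. Math. Soc. 338 (1993), 953--969.

\bibitem{SU} J. Sylvester and G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. 125 (1987), 153--169.

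\end{thebibliography}

\end{document}
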